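\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\ep}{\varepsilon}
\newcommand{\cc}{\subset\subset}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[On Runge approximation in Banach spaces]{On Runge approximation in Banach spaces with the bounded approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46G20; Secondary 32E30, 46B28}
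\keywords{Holomorphic mapping, entire mapping, Runge approximation, bounded approximation property, Banach space}

\begin{abstract}
L.~Lempert asked whether a holomorphic function on a ball of a Banach space
can be approximated by entire functions, uniformly on smaller balls. We show
that it can in every separable space with the bounded approximation property,
for every equivalent norm and all radii. This covers all spaces with a Schauder
basis, in particular $C[0,1]$ and $L_1[0,1]$; the earlier results needed an
unconditional structure. The theorem holds for vector-valued mappings on
arbitrary open convex sets. The main tool resembles a
gluing construction for convex functions due to P.~Hartman, L.~Vesel\'y and
L.~Zaj\'\i\v cek.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X,Y$ be complex Banach spaces and $\Omega\subset X$ an open set. A
holomorphic mapping $f\colon\Omega\to Y$ will be called {\em approximable} on a
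set $S\subset\Omega$ if, for each $\ep>0$, there is an entire mapping
$g\colon X\to Y$ with $\|f-g\|<\ep$ on $S$. In infinite dimensions, a
holomorphic function on a ball may be unbounded on a smaller concentric ball,
and then no polynomial can serve as $g$. We deal with the following two
questions, which go back to Lempert \cite{L1,L2,L3}.
\begin{enumerate}
\item[(Q1)] Is every holomorphic mapping on an open ball of radius $R$ in $X$
approximable on each concentric ball of radius $r<R$?
\item[(Q2)] Is this true at least for $r=\mu R$, where $\mu>0$ depends only on $X$?
\end{enumerate}

Lempert proved such approximation theorems for $\ell_1$ in \cite{L1}, and for
(suitably normed) spaces with an unconditional basis in \cite{L2}; see also
Josefson \cite{J}. Patyi \cite{P1} treated $\ell_1$-sums of finite-dimensional
spaces, and Meylan \cite{M1} answered (Q2) for spaces with an unconditional
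finite-dimensional decomposition. The problem is further discussed in \cite{L4}
and surveyed in \cite{M2}. A positive answer to (Q2) is Hypothesis~1.5 of
Lempert's work \cite{L3} on plurisubharmonic domination in spaces with a
Schauder basis. Patyi \cite{P2,P3,P4} later obtained the domination theorems by
arguments which bypass this hypothesis. As far as we know, both questions have
remained open for spaces with a Schauder basis, even for $C[0,1]$ and $L_1[0,1]$.

Our main result, Theorem~\ref{T:convex}, is the following.

\smallskip
{\em Let $X$ be a separable Banach space with the bounded approximation
property, and $\Omega\subset X$ an open convex set. Then every holomorphic
mapping of $\Omega$ into a Banach space is approximable on each bounded set
which has a positive distance from $X\setminus\Omega$.}
\smallskip

\noindent
Thus (Q1) has a positive answer in all these spaces, whichever equivalent norm
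is used, and Lempert's hypothesis holds in every space with a Schauder basis.

The method has a parallel in convex analysis. Vesel\'y and Zaj\'\i\v cek
\cite[Theorem~4.1]{VZ}, modifying a construction of Hartman \cite{Ha}, built a
global convex majorant for a convex function which is merely bounded on each
member of an increasing sequence of convex sets. The bounds may grow
arbitrarily fast, because the $n$-th correction vanishes on the sets treated
earlier. A holomorphic correction cannot vanish on an open set. In
Section~\ref{S:glue} we show that it is enough to make its $m$-th Taylor term
exponentially small in $m$ on compact sets, at a rate which improves with $n$.
The needed definitions and auxiliary facts are in Section~\ref{S:prelim}.

In Section~\ref{S:compact} we apply the gluing to sums of a compact set and a
ball (compare the sets in the proof of \cite[Theorem~4.5]{VZ}). We combine it
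with an argument by shrinking radii, modelled on the one used for domination in
\cite{L3,P2}. This already answers (Q2) in a larger class of spaces
(Theorem~\ref{T:cap}).

\smallskip
{\em If $X$ is separable and has the $\lambda$-bounded compact approximation
property, then the approximation in {\rm (Q1)} is possible whenever $r<R/\lambda$.}
\smallskip

In Section~\ref{S:main} we remove the factor $\lambda$ for spaces with the
bounded approximation property, pass from balls to convex sets, and deduce a
theorem of Oka--Weil type for noncompact sets. The two simple examples in
Section~\ref{S:ex} explain why we assume separability and boundedness. We do not
decide (Q1) or (Q2) for separable spaces which fail the bounded compact
approximation property.

\section{Preliminaries}\label{S:prelim}

All Banach spaces are complex, and $X,Y$ always stand for Banach spaces. We
write $B_Z$ for the closed unit ball of a space $Z$, abbreviate $B:=B_X$, and
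let $U(0,R)$ be the open ball of radius $R$ about the origin. The space of
continuous $m$-homogeneous polynomials from $X$ to $Y$ is denoted by
$\Pol^m(X,Y)$. Sets over which suprema are taken are assumed to be nonempty.

\begin{notation}
Let $S,T\subset X$, and let $h$ be a mapping of $S$ into $Y$.
\begin{itemize}
\item $|h|_S:=\sup\{\|h(x)\|:x\in S\}$.
\item As in \cite{VZ}, $S\cc T$ means that $S+\ep B\subset T$ for some $\ep>0$.
No compactness is implied.
\end{itemize}
\end{notation}

We use the following standard facts (see \cite{Mu}). A limit of holomorphic
mappings which is uniform on compact sets is holomorphic. If $f$ is holomorphic
on a balanced open set $\Omega$, then its Taylor series $\sum_m P_m$ at $0$
converges to $f$ at each point of $\Omega$, and
\begin{equation}\label{E:taylor}
|P_m|_S\le|f|_S\qquad\text{for each balanced }S\subset\Omega .
\end{equation}
By the {\em Cauchy inequality} we mean the estimate
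$\|c_j\|\le\kappa^{-j}\max_{|\zeta|=\kappa}\|q(\zeta)\|$ for a polynomial
$q(\zeta)=\sum_j\zeta^jc_j$ with coefficients in $Y$.

\begin{definition}
A {\em series} on $X$ is a sequence $P=(P_m)_{m\ge0}$ with $P_m\in\Pol^m(X,Y)$.
For a bounded set $S\subset X$, put
\[
\gamma(P,S):=\limsup_{m\to\infty}|P_m|_S^{1/m}.
\]
The series $P$ is {\em entire} if $\gamma(P,K)=0$ for each compact $K\subset X$.
Finally, put
\[
\rho(P,S):=\inf\{\gamma(P-Q,S):\ Q\text{ is an entire series}\}.
\]
\end{definition}

Clearly $\gamma(P+Q,S)\le\max\{\gamma(P,S),\gamma(Q,S)\}$, so the entire series
form a vector space. The sum of an entire series is an entire mapping. Both
$\gamma$ and $\rho$ are nondecreasing in $S$, we have $\rho\le\gamma$, and
\begin{equation}\label{E:hom}
\gamma(P,tS)=t\gamma(P,S),\qquad\rho(P,tS)=t\rho(P,S)\qquad(t>0).
\end{equation}

\begin{lemma}\label{L:basic}
Let $\Omega\subset X$ be a nonempty balanced open set, $f\colon\Omega\to Y$ a
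holomorphic mapping, and $P$ its Taylor series at $0$.
\begin{enumerate}
\item[(a)] For each compact balanced $K\subset\Omega$ there is $\delta>0$ with
$\gamma(P,K+\delta B)\le1$. In particular, $\gamma(P,B)<\infty$.
\item[(b)] If $S\subset\Omega$ is bounded and $\rho(P,S)<1$, then $f$ is
approximable on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For small $\delta$, the balanced set $K+\delta B$ lies in $\Omega$ and $f$
is bounded on it. Use \eqref{E:taylor}, and then \eqref{E:hom} with $K=\{0\}$.

(b) Take an entire series $Q$ with $\gamma(P-Q,S)<1$. Then
$\sum_m|P_m-Q_m|_S<\infty$. Hence the entire mappings
$\sum_{m\le k}P_m+\sum_{m>k}Q_m$ tend to $f$ uniformly on $S$ as $k\to\infty$.
\end{proof}

Let $\lambda\ge1$. A {\em $\lambda$-approximating sequence} is a sequence of
linear operators $A_n\colon X\to X$ such that $\|A_n\|\le\lambda$ and $A_nx\to x$
for each $x\in X$. The convergence is then uniform on compact sets. A separable
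space has the {\em $\lambda$-bounded compact approximation property} if and only
if it has such a sequence of compact operators. It has the {\em bounded
approximation property} if and only if, for some $\lambda$, it has such a
sequence of finite rank operators. The latter property is preserved by
equivalent renormings.

Our last auxiliary result is finite-dimensional. It combines Cartan's extension
theorem with classical interpolation at Fekete points.

\begin{lemma}\label{L:fekete}
Let $L$ be a subspace of a finite-dimensional normed space $Z$, and let $u>1$.
Then there exist $C>0$ and, for each $i\ge0$, finitely many points
$z_{i,k}\in B_L$ and polynomials $\phi_{i,k}\in\Pol^i(Z,\C)$ such that
$\sum_k|\phi_{i,k}|_{B_Z}\le Cu^i$ and
\begin{equation}\label{E:interp}
q(z)=\sum_k\phi_{i,k}(z)\,q(z_{i,k})\qquad(q\in\Pol^i(L,Y),\ z\in L).
\end{equation}
\end{lemma}

\begin{proof}
Fix $v\in(1,u)$. By Cartan's theorem, a holomorphic function on a closed
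submanifold of a Stein manifold extends holomorphically to the whole manifold
(see \cite[Section~7.4]{Ho}). So restriction maps the Fr\'echet space of
holomorphic functions on the open unit ball of $Z$ onto the corresponding space
for $L$. By the open mapping theorem, there is $C_0$ such that each scalar
polynomial $q$ on $L$ has a holomorphic extension $h$ to the open unit ball of
$Z$ with $|h|_{v^{-1}B_Z}\le C_0|q|_{B_L}$. If $q\in\Pol^i(L,\C)$, then the
$i$-th Taylor term $\widetilde q$ of $h$ also extends $q$, and \eqref{E:taylor} gives
\[
|\widetilde q|_{B_Z}\le C_0v^i|q|_{B_L}.
\]

Let $q_1,\dots,q_d$ be a basis of $\Pol^i(L,\C)$; note that $d\le(i+1)^{\dim L}$.
Choose $z_{i,1},\dots,z_{i,d}\in B_L$ which maximize the modulus of
$D:=\det(q_j(z_{i,k}))_{j,k}$. Linear independence gives $D\ne0$. Replacing
$z_{i,k}$ in the determinant by a variable $z\in L$ and dividing by $D$, we get
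$\ell_k\in\Pol^i(L,\C)$ with $|\ell_k|_{B_L}\le1$ and $\ell_k(z_{i,l})=\delta_{kl}$.
Thus $q=\sum_k q(z_{i,k})\ell_k$ for each $q\in\Pol^i(L,\C)$, and, by the
Hahn--Banach theorem, also for each $q\in\Pol^i(L,Y)$. Put
$\phi_{i,k}:=\widetilde\ell_k$. Then
$\sum_k|\phi_{i,k}|_{B_Z}\le C_0(i+1)^{\dim L}v^i\le Cu^i$ for a suitable $C$.
\end{proof}

\section{Gluing of approximations}\label{S:glue}

The next proposition passes from the members $S_n$ of an increasing sequence of
sets to a single set $S$. As in \cite[Theorem~4.1]{VZ}, nothing is assumed about
the growth of the constants $C_n$. The simplest example of the maps $E_n$ below
is $(E_np)(x,w)=p(A_nx+w)$.

\begin{proposition}\label{P:glue}
Let $\{A_n\}$ be a $\lambda$-approximating sequence in $X$ and $\tau>0$. Let $S$
and $S_1\subset S_2\subset\dots$ be subsets of $X$ such that $\tau B\subset S$
and $S\cup\bigcup_nS_n$ is bounded. Suppose that for each $n\in\N$ we have a
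constant $C_n>0$ and linear maps
$E_n\colon\Pol^m(X,Y)\to\Pol^m(X\times X,Y)$ $(m\ge0)$ such that:
\begin{enumerate}
\item[(E1)] $(E_np)(x,x-A_nx)=p(x)$ for all $p$ and all $x\in X$;
\item[(E2)] $|E_np|_{S\times\tau B}\le C_n|p|_{S_n}$ for all $p$, of any degree;
\item[(E3)] $(E_nQ_m)_m$ is an entire series on $X\times X$ whenever $Q$ is an
entire series on $X$.
\end{enumerate}
Then each series $P$ with $\gamma(P,B)<\infty$ satisfies
\[
\rho(P,S)\le\sup_n\rho(P,S_n).
\]
\end{proposition}

\begin{proof}
We may assume that $\{C_n\}$ is nondecreasing. Fix $t>1$.

\smallskip
{\em Step 1: truncation operators.}
Choose $\kappa\in(0,1)$ such that $\kappa\|x-A_nx\|\le\tau$ for all $x\in S$ and
$n\in\N$, and then $\theta\in(0,1)$ such that $\kappa^{-\theta}\le t$. For
$p\in\Pol^m(X,Y)$, write
\begin{equation}\label{E:expand}
(E_np)\bigl(x,\zeta(x-A_nx)\bigr)=\sum_{j=0}^m\zeta^jp_{n,j}(x)
\qquad(x\in X,\ \zeta\in\C).
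\end{equation}
Each $p_{n,j}$ belongs to $\Pol^m(X,Y)$ and depends linearly on $p$. By (E1),
$\sum_jp_{n,j}=p$. Define a linear operator $H_n$ on $\Pol^m(X,Y)$ by
\[
H_np:=\sum_{0\le j\le\theta m}p_{n,j}.
\]
We claim that these operators have the following properties.
\begin{enumerate}
\item[(a)] $|H_np|_S\le(m+1)C_nt^m|p|_{S_n}$ for all $n$, $m$ and $p\in\Pol^m(X,Y)$.
\item[(b)] For each compact $K\subset X$ and each $\ep>0$ there is $n_0$ such that
\[
|p-H_np|_K\le(m+1)C_n\ep^m|p|_{S_n}
\]
for all $n\ge n_0$, $m\ge0$ and $p\in\Pol^m(X,Y)$.
\item[(c)] If $Q$ is an entire series, then so is $(H_nQ_m)_m$, for each $n$.
\end{enumerate}

If $x\in S$ and $|\zeta|=\kappa$, then the argument of $E_np$ in
\eqref{E:expand} lies in $S\times\tau B$. So (E2) and the Cauchy inequality give
$|p_{n,j}|_S\le\kappa^{-j}C_n|p|_{S_n}$. Since $\kappa^{-j}\le t^m$ for
$j\le\theta m$, we get (a).

To prove (b), choose $M>0$ with $K\subset M\tau B$, then $\delta\in(0,1)$ with
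$M\delta^\theta\le\ep$, and finally $n_0$ such that $\|x-A_nx\|\le\delta M\tau$
for $x\in K$ and $n\ge n_0$. For such $x,n$ and $|\zeta|=1/\delta$, the argument
of $E_np$ in \eqref{E:expand} lies in $M(\tau B\times\tau B)\subset M(S\times\tau B)$.
Hence, for $j>\theta m$,
\[
|p_{n,j}|_K\le\delta^jM^mC_n|p|_{S_n}\le\ep^mC_n|p|_{S_n},
\]
and (b) follows by summing over these $j$.

If $K$ is compact, then so is $K':=\{(x,\zeta(x-A_nx)):x\in K,\ |\zeta|=1\}$,
and $|H_np|_K\le(m+1)|E_np|_{K'}$. Thus (E3) implies (c).

\smallskip
{\em Step 2: the construction.}
The number $\gamma(P,\bigcup_nS_n)$ is finite by \eqref{E:hom}. Fix real numbers
\[
\sigma>\sup_n\rho(P,S_n),\qquad
\Lambda>\max\Bigl\{\sigma,\ \gamma\bigl(P,\textstyle\bigcup_nS_n\bigr)\Bigr\}.
\]
For each $n$, write $P=Q^n+R^n$, where $Q^n$ is an entire series and
$\gamma(R^n,S_n)<\sigma$ (here $n$ is an upper index). Then
$\gamma(Q^n,S_n)<\Lambda$. So there are constants $D_n>0$ such that, for all $m$,
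\begin{equation}\label{E:Dn}
|R^n_m|_{S_n}\le D_n\sigma^m,\qquad
|P_m|_{S_n}\le D_n\Lambda^m,\qquad
|Q^n_m|_{S_n}\le D_n\Lambda^m .
\end{equation}
It is important that $\Lambda$ does not depend on $n$.

Let $N(m)$ be the largest $N\in\{0,\dots,m\}$ with $2\sum_{n=1}^NC_nD_n\le m$.
Then $N(m)\to\infty$. Put $H_0:=0$ and define a series $R$ by
\[
R_m:=\sum_{n=1}^{N(m)}(H_n-H_{n-1})R^n_m .
\]
By (a), \eqref{E:Dn} and the monotonicity of $\{S_n\}$ and $\{C_n\}$,
\[
|R_m|_S\le\sum_{n=1}^{N(m)}2(m+1)C_nD_n(t\sigma)^m\le m(m+1)(t\sigma)^m .
\]
Consequently $\gamma(R,S)\le t\sigma$.

\smallskip
{\em Step 3: the series $P-R$ is entire.}
Substituting $R^n_m=P_m-Q^n_m$ and summing the telescoping part, we obtain
\begin{equation}\label{E:tele}
P_m-R_m=\bigl(P_m-H_{N(m)}P_m\bigr)+\sum_{n=1}^{N(m)}(H_n-H_{n-1})Q^n_m .
\end{equation}
Let $K\subset X$ be compact and $\ep>0$. Take $n_0$ from (b), and consider $m$
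so large that $N(m)>n_0$. By (b) and \eqref{E:Dn},
\[
|P_m-H_{N(m)}P_m|_K\le m(m+1)(\ep\Lambda)^m .
\]
For $n>n_0$, write $H_n-H_{n-1}=(I-H_{n-1})-(I-H_n)$ and apply (b) twice. This gives
\begin{align*}
\sum_{n=n_0+1}^{N(m)}\bigl|(H_n-H_{n-1})Q^n_m\bigr|_K
&\le\sum_{n=n_0+1}^{N(m)}2(m+1)C_nD_n(\ep\Lambda)^m\\
&\le m(m+1)(\ep\Lambda)^m .
\end{align*}
The remaining part $\sum_{n=1}^{n_0}(H_n-H_{n-1})Q^n_m$ of \eqref{E:tele} is the
$m$-th term of an entire series, by (c). Therefore $\gamma(P-R,K)\le\ep\Lambda$.
Since $\ep$ and $K$ were arbitrary, $P-R$ is entire.

It follows that $\rho(P,S)\le\gamma(R,S)\le t\sigma$. Now let $t\to1$ and
$\sigma\to\sup_n\rho(P,S_n)$.
\end{proof}

\section{Approximation around compact sets}\label{S:compact}

In Lemma~\ref{L:basic}(a), the radius $\delta$ depends on $f$ and $K$. We now
show that, once $\gamma$ is replaced by $\rho$, the radius depends only on the
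distance of $K$ from the boundary.

\begin{proposition}\label{P:compact}
Let $X$ have a $\lambda$-approximating sequence $\{A_n\}$ of compact operators.
Let $\Omega\subset X$ be a balanced open set, $f\colon\Omega\to Y$ a holomorphic
mapping, and $P$ its Taylor series at $0$. If $K_0$ is a nonempty compact
balanced set, $r>0$ and $K_0+\lambda rB\cc\Omega$, then $\rho(P,K_0+rB)\le1$.
\end{proposition}

\begin{proof}
Fix $\ep>0$ with $K_0+(\lambda r+\ep)B\subset\Omega$. Put $\eta_0:=r$ and choose
$\eta_j>0$ $(j\ge1)$ with $(\lambda+1)\sum_{j\ge1}\eta_j\le\ep$. The numbers
$\beta_j:=\sum_{i\ge j}(\lambda\eta_i+\eta_{i+1})$ satisfy
$\beta_0\le\lambda r+\ep$ and $\beta_j\to0$.

Suppose that the assertion fails. We construct nonempty compact balanced sets
$K_1,K_2,\dots$ such that, for each $j\ge0$,
\begin{gather}
\rho(P,K_j+\eta_jB)>1,\label{E:bad}\\
K_{j+1}\subset K_j+(\lambda\eta_j+\eta_{j+1})B.\label{E:near}
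\end{gather}
For $j=0$, \eqref{E:bad} is our assumption. Let $K_j$ satisfying \eqref{E:bad}
be given. After dropping finitely many operators, we have
$\|A_nx-x\|\le\eta_{j+1}$ for all $x\in K_j$ and all $n$. Put
\[
S:=K_j+\eta_jB,\qquad
L_n:=\overline{A_1(S)\cup\dots\cup A_n(S)},\qquad
S_n:=L_n+\eta_{j+1}B .
\]
The sets $L_n$ are compact, balanced and increasing, and they all lie in the
closed bounded set $K_j+(\lambda\eta_j+\eta_{j+1})B$. The assumptions of
Proposition~\ref{P:glue} hold with
\[
\tau:=\min\{\eta_j,\eta_{j+1}\},\qquad(E_np)(x,w):=p(A_nx+w),\qquad C_n:=1 .
\]
Indeed, $\tau B\subset S$ since $0\in K_j$; (E1) and (E2) are immediate; (E3)
holds since $(x,w)\mapsto A_nx+w$ maps compact sets to compact sets; and
$\gamma(P,B)<\infty$ by Lemma~\ref{L:basic}(a). Hence \eqref{E:bad} implies that
$\rho(P,S_n)>1$ for some $n$. We put $K_{j+1}:=L_n$, which completes the
induction step.

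By \eqref{E:near}, for each $j$,
\[
\bigcup_{l\ge0}K_l\subset(K_0\cup\dots\cup K_j)+\beta_jB .
\]
So the union on the left is totally bounded. Its closure $K$ is compact and
balanced, and $K\subset K_0+\beta_0B\subset\Omega$. By Lemma~\ref{L:basic}(a),
$\gamma(P,K+\delta B)\le1$ for some $\delta>0$. This contradicts \eqref{E:bad}
as soon as $\eta_j\le\delta$.
\end{proof}

\begin{theorem}\label{T:cap}
Let $X$ be a separable Banach space with the $\lambda$-bounded compact
approximation property, $Y$ a Banach space, and $0<r<R/\lambda$. Then each
holomorphic mapping $f\colon U(0,R)\to Y$ is approximable on $rB$.
\end{theorem}

\begin{proof}
Fix $r'\in(r,R/\lambda)$, and let $P$ be the Taylor series of $f$.
Proposition~\ref{P:compact} with $K_0=\{0\}$ gives $\rho(P,r'B)\le1$. Thus
$\rho(P,rB)\le r/r'<1$ by \eqref{E:hom}, and Lemma~\ref{L:basic}(b) applies.
\end{proof}

\begin{remark}
By an example of Willis \cite{W}, Theorem~\ref{T:cap} covers some spaces which
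fail the approximation property.
\end{remark}

\section{Approximation on balls and convex sets}\label{S:main}

The factor $\lambda$ in Theorem~\ref{T:cap} appears because the point $A_nx$ can
leave the ball which contains $x$. For operators of finite rank, there is a
better choice of the maps $E_n$. The point of the next lemma is that $\tau$
depends neither on $A$ nor on $F$.

\begin{lemma}\label{L:ext}
For any $0<r<s$ there exists $\tau\in(0,r]$ with the following property. Let
$A\colon X\to X$ be a bounded linear operator with range in a finite-dimensional
subspace $F\subset X$. Then there are $C>0$ and linear maps
$E\colon\Pol^m(X,Y)\to\Pol^m(X\times X,Y)$ $(m\ge0)$ such that, for all $m$ and
$p\in\Pol^m(X,Y)$,
\begin{enumerate}
\item[(a)] $(Ep)(x,x-Ax)=p(x)$ for each $x\in X$;
\item[(b)] $\|(Ep)(x,w)\|\le C|p|_{sB_F+w}$ whenever $\|x\|\le r$ and $\|w\|\le\tau$.
\end{enumerate}
\end{lemma}

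\begin{proof}
Fix $u\in(1,2)$ with $u^3r<s$, and put $\tau:=(u-1)r$. Let $A$ and $F$ be given.
Taking norming functionals for a sufficiently fine finite net in the unit sphere
of $F$, we find a linear operator $J\colon X\to\ell_\infty^N$ with $\|J\|\le1$
and $\|a\|\le u\|Ja\|$ for $a\in F$. Equip $Z:=\ell_\infty^N\times\ell_\infty^N$
with the norm $\|(v,y)\|:=\max\{\|v\|/r,\|y\|/\tau\}$, and put
\[
L:=\{(v,y)\in Z:\ v-y\in J(F)\}.
\]
Since $J$ is injective on $F$, the formula $J\alpha(v,y)=v-y$ defines a linear
map $\alpha\colon L\to F$. We have
\begin{equation}\label{E:alpha}
\|\alpha(z)\|\le u(r+\tau)=u^2r\qquad(z\in B_L).
\end{equation}
Let $z_{i,k}$, $\phi_{i,k}$ and a constant $C'$ be given by Lemma~\ref{L:fekete}
for $Z$, $L$ and $u$.

For $p\in\Pol^m(X,Y)$, write $p(a+w)=\sum_{i=0}^mp_i(a,w)$, where the polynomial
$p_i$ is $i$-homogeneous in $a$ and $(m-i)$-homogeneous in $w$. Define
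\[
(Ep)(x,w):=\sum_{i=0}^m\sum_k\phi_{i,k}(Jx,Jw)\;p_i\bigl(\alpha(z_{i,k}),w\bigr).
\]
Then $Ep\in\Pol^m(X\times X,Y)$, and $E$ is linear.

To prove (a), fix $x$ and put $w:=x-Ax$. The point $z:=(Jx,Jw)$ belongs to $L$,
and $\alpha(z)=Ax$. Applying \eqref{E:interp} to the polynomials
$p_i(\alpha(\cdot),w)\in\Pol^i(L,Y)$, we get
$(Ep)(x,w)=\sum_ip_i(Ax,w)=p(x)$.

To prove (b), let $\|x\|\le r$ and $\|w\|\le\tau$, so that $(Jx,Jw)\in B_Z$. For
$a=\alpha(z_{i,k})$, apply the Cauchy inequality to $\zeta\mapsto p(\zeta a+w)$
on the circle $|\zeta|=s/(u^2r)$. By \eqref{E:alpha}, we obtain
$\|p_i(a,w)\|\le(u^2r/s)^i|p|_{sB_F+w}$. Hence (b) holds with
$C:=C'\sum_{i\ge0}(u^3r/s)^i<\infty$.
\end{proof}

Now we can answer (Q1).

\begin{theorem}\label{T:ball}
Let $X$ be a separable Banach space with the bounded approximation property, $Y$
a Banach space, and $0<r<R$. Then each holomorphic mapping $f\colon U(0,R)\to Y$
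is approximable on $rB$.
\end{theorem}

\begin{proof}
Let $P$ be the Taylor series of $f$, and $\{A_n\}$ a $\lambda$-approximating
sequence of finite rank operators. Choose $r<r'<s<R$ and $\eta>0$ with
$s+\lambda\eta<R$. Put
\[
F_n:=A_1(X)+\dots+A_n(X),\qquad S:=r'B,\qquad S_n:=sB_{F_n}+\eta B .
\]
Proposition~\ref{P:compact} with $K_0=sB_{F_n}$ gives $\rho(P,S_n)\le1$ for each $n$.

Take $\tau$ from Lemma~\ref{L:ext} for the pair $r'<s$. Decreasing $\tau$, we may
assume that $\tau\le\eta$. Let $E_n$ and $C_n$ be given by that lemma for $A_n$
and $F_n$. Then $\tau B\subset S$, and (E1) and (E2) follow from (a) and (b) of
the lemma. Every compact subset of $X\times X$ lies in a set $M(K\times K)$ with
$M>0$ and $K\subset\tau B$ compact. By Lemma~\ref{L:ext}(b),
\[
|E_np|_{M(K\times K)}\le M^mC_n|p|_{sB_{F_n}+K}\qquad(p\in\Pol^m(X,Y)).
\]
Since $sB_{F_n}+K$ is compact, (E3) holds as well.

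Proposition~\ref{P:glue} now yields $\rho(P,r'B)\le1$. So $\rho(P,rB)<1$, and we
conclude by Lemma~\ref{L:basic}(b).
\end{proof}

Since Theorem~\ref{T:ball} allows an arbitrary equivalent norm, convex sets can
be reduced to balls. We do this by a holomorphic substitute for the radial
projection used in \cite[Theorem~2.3]{VZ}. The scalar factor is a peak function
composed with a conformal map, a standard device in the theory of uniform
algebras.

\begin{lemma}\label{L:radial}
Let $\Omega\subset X$ be open and convex, and let $S$ be a bounded set with
$0\in S\cc\Omega$. Then there exist an equivalent norm on $X\times\C$ with open
unit ball $W$, a number $r\in(0,1)$ and a holomorphic mapping
$\Phi\colon W\to\Omega$ such that $S\times\{1\}\subset rW$ and $\Phi(x,1)=x$ for
$x\in S$.
\end{lemma}

\begin{proof}
Passing to the convex hull, we may assume that $S$ is convex. Choose $M,\ep>0$
with $S\subset MB$ and $S+3\ep B\subset\Omega$. Let $\Gamma$ be the absolutely
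convex hull of $S\times\{1\}$.

Consider $(x,t)\in\Gamma$, say $(x,t)=\sum_kc_k(x_k,1)$ with $x_k\in S$ and
$\sum_k|c_k|\le1$. Then $\|x\|\le M$, $|t|\le1$, and the point
$x':=\sum_k|c_k|x_k$ belongs to $S$. The identity
$\bigl|c-|c|\bigr|^2=2|c|(|c|-\operatorname{Re}c)$ and the Cauchy--Schwarz
inequality give
\begin{equation}\label{E:cone}
\|x-x'\|\le M\sum_k\bigl|c_k-|c_k|\bigr|
\le M\sqrt{2(1-\operatorname{Re}t)}\le M\sqrt{2|1-t|}.
\end{equation}

Let $\chi$ be a conformal map of the open unit disc onto the convex domain
$G:=\{\zeta\in\C:\dist(\zeta,[0,1])<\ep/M\}$ with $\chi(0)=0$, and let
$w_0:=\chi^{-1}(1)$. For $N\in\N$, the function
\[
\psi(t):=\chi\Bigl(w_0\Bigl(\frac{1+t}2\Bigr)^{N}\Bigr)
\]
is holomorphic in a neighbourhood of the closed unit disc, takes values in $G$,
and satisfies $\psi(1)=1$. On the compact set
$T:=\{t:|t|\le1,\ M\sqrt{2|1-t|}\ge\ep\}$ we have $|1+t|<2$. So we can fix $N$
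such that $|\psi|\le\ep/M$ on $T$. Put $\Phi(x,t):=\psi(t)x$; then $\Phi(x,1)=x$.

We claim that $\Phi(\Gamma)\subset S+2\ep B$. Let $(x,t)\in\Gamma$. If $t\in T$,
then $\|\Phi(x,t)\|\le\ep$, which suffices since $0\in S$. If $t\notin T$, then
$\|x-x'\|\le\ep$ by \eqref{E:cone}. Choose $b\in[0,1]$ with $|\psi(t)-b|<\ep/M$.
Then $bx'\in S$ and $\|\Phi(x,t)-bx'\|\le2\ep$. This proves the claim.

For some $\delta_0>0$, the mapping $\Phi$ is holomorphic and Lipschitz on the set
$\{(x,t):\|x\|<M+1,\ |t|<1+\delta_0\}$. Hence, for small $\delta>0$, it maps
\[
W:=\Gamma+\{(x,t):\|x\|<\delta,\ |t|<\delta\}
\]
holomorphically into $S+3\ep B\subset\Omega$. Being open, bounded and absolutely
convex, $W$ is the open unit ball of an equivalent norm. Since $\Gamma$ is
bounded, $r^{-1}\Gamma\subset W$ for $r<1$ close to $1$.
\end{proof}

\begin{theorem}\label{T:convex}
Let $X$ be a separable Banach space with the bounded approximation property, $Y$
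a Banach space, and $\Omega\subset X$ an open convex set. Then each holomorphic
mapping $f\colon\Omega\to Y$ is approximable on each bounded set $S\cc\Omega$.
\end{theorem}

\begin{proof}
After a translation, $0\in S$. Take $W$, $r$ and $\Phi$ from
Lemma~\ref{L:radial}. The renormed space $X\times\C$ is separable and has the
bounded approximation property. Given $\ep>0$, Theorem~\ref{T:ball} provides an
entire mapping $h\colon X\times\C\to Y$ with $\|f\circ\Phi-h\|<\ep$ on $rW$.
Then $g:=h(\cdot,1)$ is entire and $\|f-g\|<\ep$ on $S$.
\end{proof}

As an application, we obtain a theorem of Oka--Weil type, in which $\Omega$ need
not be convex or even connected. We use the following special case of
\cite[Theorem~1.4(c)]{P2}, which is based on \cite{LP}.

\smallskip
{\em Let $\Omega'$ be an open convex set in a separable Banach space with the
bounded approximation property, and $M$ a closed split complex submanifold of
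$\Omega'$. Then each holomorphic mapping of $M$ into a Banach space extends
holomorphically to $\Omega'$.}
\smallskip

\noindent
Here ``split'' means that, in suitable local holomorphic coordinates, $M$ is a
complemented subspace.

\begin{corollary}
Let $X$ be a separable Banach space with the bounded approximation property, let
$Y,Z$ be Banach spaces, and let $\Psi\colon X\to Z$ be entire. Put
$\Omega:=\{x\in X:\|\Psi(x)\|<1\}$. Then each holomorphic mapping
$f\colon\Omega\to Y$ is approximable on each bounded set $S$ with $|\Psi|_S<1$.
\end{corollary}

\begin{proof}
Since $\Psi(X)$ is separable, the Banach--Mazur theorem allows us to assume that
$Z=C[0,1]$. Then $X\times Z$ is separable and has the bounded approximation
property. The set $M:=\{(x,\Psi(x)):x\in\Omega\}$ is closed in the open convex
set $\Omega':=\{(x,z):\|z\|<1\}$. The biholomorphic map
$(x,z)\mapsto(x,z-\Psi(x))$ shows that $M$ is a split submanifold. Hence there
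is a holomorphic $\widetilde f\colon\Omega'\to Y$ with
$\widetilde f(x,\Psi(x))=f(x)$ for $x\in\Omega$. The set
$S':=\{(x,\Psi(x)):x\in S\}$ is bounded and $S'\cc\Omega'$. Given $\ep>0$,
Theorem~\ref{T:convex} provides an entire $h$ with $\|\widetilde f-h\|<\ep$ on
$S'$. It remains to put $g(x):=h(x,\Psi(x))$.
\end{proof}

\section{Counterexamples}\label{S:ex}

The two examples below show that neither the separability of $X$ nor the
boundedness of $S$ can be omitted in Theorem~\ref{T:convex}. We claim no novelty
for them. The first one is a direct consequence of Dineen's theorem \cite{D}
that every entire function on $\ell_\infty$ is bounded on the set of unit
vectors $\{e_n:n\in\N\}$; compare \cite{L4,M2}.

\begin{example}
For each $r\in(0,1)$, the space $\ell_\infty$ (which has the bounded
approximation property) admits an equivalent norm such that some holomorphic
function on $U(0,1)$ is not approximable on $rB$.
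\end{example}

\begin{proof}
Put $\|x\|:=\max\{\frac r2\|x\|_\infty,\ \limsup_n|x_n|\}$. The series
$f(x):=\sum_{n\ge1}(x_n)^n$ converges locally uniformly on the open set
$\{x:\limsup_n|x_n|<1\}$, which contains $U(0,1)$. We have $\|2e_n\|=r$ and
$f(2e_n)=2^n$. If $g$ is entire, then Dineen's theorem, applied to
$x\mapsto g(2x)$, shows that $\{g(2e_n)\}$ is bounded. So $f-g$ is unbounded
on $rB$.
\end{proof}

\begin{example}
The function $f(z,w):=w/(1-z)$ is holomorphic on
$\Omega:=\{(z,w)\in\C^2:|z|<1\}$, but it is not approximable on the set
$S:=\{(z,w):|z|<\frac12\}\cc\Omega$.
\end{example}

\begin{proof}
Suppose that $g$ is entire and $f-g$ is bounded on $S$. By Liouville's theorem,
$f-g$ does not depend on $w$ there. Hence the entire function
$\frac{\partial g}{\partial w}(\cdot,0)$ equals $1/(1-z)$ for $|z|<\frac12$,
which is impossible.
\end{proof}

\begin{thebibliography}{99}

\bibitem{D} S.~Dineen, {\em Bounding subsets of a Banach space},
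Math. Ann. {\bf 192} (1971), 61--70.

\bibitem{Ha} P.~Hartman, {\em On functions representable as a difference of
convex functions}, Pacific J. Math. {\bf 9} (1959), 707--713.

\bibitem{Ho} L.~H\"ormander, {\em An Introduction to Complex Analysis in Several
Variables}, 3rd ed., North-Holland, Amsterdam, 1990.

\bibitem{J} B.~Josefson, {\em Approximations of holomorphic functions in certain
Banach spaces}, Internat. J. Math. {\bf 15} (2004), 467--471.

\bibitem{L1} L.~Lempert, {\em Approximation de fonctions holomorphes d'un nombre
infini de variables}, Ann. Inst. Fourier (Grenoble) {\bf 49} (1999), 1293--1304.

\bibitem{L2} L.~Lempert, {\em Approximation of holomorphic functions of
infinitely many variables II}, Ann. Inst. Fourier (Grenoble) {\bf 50} (2000),
423--442.

\bibitem{L3} L.~Lempert, {\em Plurisubharmonic domination},
J. Amer. Math. Soc. {\bf 17} (2004), 361--372.

\bibitem{L4} L.~Lempert, {\em A note on holomorphic approximation in Banach
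spaces}, Period. Math. Hungar. {\bf 56} (2008), 241--245.

\bibitem{LP} L.~Lempert and I.~Patyi, {\em Analytic sheaves in Banach spaces},
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 40} (2007), 453--486.

\bibitem{M1} F.~Meylan, {\em Approximation of holomorphic functions in Banach
spaces admitting a Schauder decomposition}, Ann. Scuola Norm. Sup. Pisa Cl. Sci.
(5) {\bf 5} (2006), 13--19.

\bibitem{M2} F.~Meylan, {\em Holomorphic approximation in Banach spaces: a
survey}, arXiv:1404.1726.

\bibitem{Mu} J.~Mujica, {\em Complex Analysis in Banach Spaces},
North-Holland, Amsterdam, 1986.

\bibitem{P1} I.~Patyi, {\em On the $\bar\partial$-equation in a Banach space},
Bull. Soc. Math. France {\bf 128} (2000), 391--406.

\bibitem{P2} I.~Patyi, {\em On holomorphic domination, I},
Bull. Sci. Math. {\bf 135} (2011), 303--311; arXiv:0910.0476.

\bibitem{P3} I.~Patyi, {\em Plurisubharmonic domination in Banach spaces},
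Adv. Math. {\bf 227} (2011), 245--252; arXiv:1010.3740.

\bibitem{P4} I.~Patyi, {\em On holomorphic domination, II},
C. R. Math. Acad. Sci. Paris {\bf 353} (2015), 501--503.

\bibitem{VZ} L.~Vesel\'y and L.~Zaj\'\i\v cek, {\em On extensions of d.c.\
functions and convex functions}, J. Convex Anal. {\bf 17} (2010), 427--440.

\bibitem{W} G.~Willis, {\em The compact approximation property does not imply
the approximation property}, Studia Math. {\bf 103} (1992), 99--108.

\end{thebibliography}

\end{document}
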